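\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\def\C{\mathbb C}\def\R{\mathbb R}\def\E{\mathbb E}
\def\bP{\mathbb P}\def\bW{\mathbb W}
\def\cP{\mathcal P}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cR{\mathcal R}\def\cX{\mathcal X}
\def\d{\mathrm d}\def\eps{\epsilon}\def\bz{\mathbf z}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\dv{\operatorname{div}}\def\wto{\rightharpoonup}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1} (\emph{#2}).}

\title{Large Deviations of the Planar Coulomb Dynamics\\
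at the Ginibre Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Langevin dynamics of the planar Coulomb gas is the two-dimensional
analogue of Dyson's Brownian motion. We prove a full sample path large
deviation principle at speed $N^2$ for every inverse temperature
$\beta\le2\sqrt2$, which includes the Ginibre value $\beta=2$. The rate
function is the usual quadratic action plus an explicit cost for mass
carried by rectifiable curves. For all $\beta$ the upper and lower bounds
agree on paths without such mass, and for large $\beta$ the principle with
this rate function is false. Both bounds come from a comparison theorem for
an Eikonal equation on the Wasserstein space, proved by penalization with
negative Sobolev norms.
\end{abstract}

\section{Introduction}

Let $N$ charges move in the complex plane according to
\begin{equation}\label{e.sde}
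\d Z^i_t=\Big(\frac1N\sum_{j\ne i}\frac{Z^i_t-Z^j_t}{|Z^i_t-Z^j_t|^2}-Z^i_t\Big)\d t
+\sqrt{\frac2{\beta N}}\ \d W^i_t ,
\end{equation}
where $\beta>0$ is fixed and the $W^i$ are independent planar Brownian
motions. The invariant law is proportional to
$\prod_{i<j}|z_i-z_j|^\beta\exp(-\frac{\beta N}2\sum_i|z_i|^2)$, and for
$\beta=2$ it is the law of the spectrum of a complex Ginibre matrix.
Bolley, Chafa\"\i\ \& Fontbona \cite{BCF} studied this dynamics as the
planar counterpart of Dyson's Brownian motion. We ask for the probability
that the empirical measure $\mu^N_t$ of the charges follows a given path
$(\mu_t)_{t\le T}$.

Let $E_\mu$ be the electric field of $\mu$, taken as a principal value, and
let $\theta_\mu(z)=\lim_{r\downarrow0}\mu(B(z,r))/2r$ be its linear density.
For $\beta\le2\sqrt2$ the answer is $\exp(-\beta N^2(I(\mu)+o(1)))$, with
\begin{equation}\label{e.rate}
I(\mu)=\inf_b\ \frac14\int_0^T\!\!\int
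\Big(|b_t-E_{\mu_t}+z|^2+\frac{\pi^2}3\,\theta_{\mu_t}^2\Big)\d\mu_t\,\d t,
\qquad \partial_t\mu+\dv(b\mu)=0 .
\end{equation}
The first term is the one predicted by Girsanov's formula. The second is
zero for absolutely continuous measures, and it is the price of holding
charge on a curve. The control problem behind \eqref{e.rate} leads to the
Eikonal equation
\begin{equation}\label{e.hj}
-\partial_tv(t,\mu)+\mu\big(|\nabla\partial_\mu v(t,\mu)|^2\big)
=\ell(t,\mu)+\tfrac14\Gamma_\kappa(\mu),
\end{equation}
where $\partial_\mu$ is the linear derivative, $\ell$ is a running cost, and
$$
\Gamma_\kappa(\mu)=\mu\big(|E_\mu-z|^2\big)+\kappa\,\frac{\pi^2}3\mu(\theta_\mu^2).
$$
Formula \eqref{e.rate} corresponds to $\kappa=1$. The potential
$\Gamma_\kappa$ is discontinuous, and is infinite on a dense set.

Sample path large deviations for mean field diffusions go back to Dawson \&
G\"artner \cite{DG}. For Dyson's Brownian motion, Cabanal-Duvillard \&
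Guionnet \cite{CDG} proved the upper bound, and Guionnet \& Zeitouni
\cite{GZ} the full principle. The results for singular forces of Fontbona
\cite{Fo}, Hoeksema \emph{et al.}~\cite{HHMT}, Chen \& Ge \cite{CG} and
Hess-Childs \cite{HC} concern noise of order one and the speed $N$. In that
regime a Laplacian survives in the limit and regularizes every path of
finite cost. As noted in \cite{HC}, the method of that paper does not reach
vanishing noise. To our knowledge, no sample path large deviation principle
was known for \eqref{e.sde}, for any $\beta$.

The main result is Theorem \ref{t.ldp}. For well prepared initial data with
a bounded, compactly supported limiting density, it gives the full principle
when $\beta\le2\sqrt2$. For larger $\beta$ it gives the same lower bound,
and an upper bound with a smaller positive coefficient of $\theta^2_\mu$.
Some restriction on $\beta$ is necessary, by Proposition \ref{p.cold}. We do
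not claim that $2\sqrt2$ is the exact threshold, and above it we do not
determine the cost of paths that charge curves.

The method is that of Soner \& Yan \cite{SY}. They compare each
semicontinuous sub- or supersolution with a regular control problem, and
penalize by a negative Sobolev norm, so that the regular side controls the
quadratic term of the Hamiltonian. Theorem \ref{t.compare} does this twice.
Supersolutions are compared in $H^{-4}$ with the value functions of
\cite{SY}, whose Lipschitz regularity rests on the work of Daudin, Delarue
\& Jackson \cite{DDJ}. Subsolutions are compared in $\dot H^{-1}$ with
Lipschitz flows. The latter penalty is the modulated energy of Duerinckx
\cite{Du} and Serfaty \cite{Se}, and we use their stress tensor estimate in
its continuum form.

The Hamilton--Jacobi approach to large deviations is developed in the book
of Feng \& Kurtz \cite{FK}. Recently, Bertucci, Lions \& Souganidis
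\cite{BLS} proved comparison for the controlled Dyson equation on the line,
and Pesce \cite{Pe} applied viscosity solutions to large deviations of mean
field systems on the torus. For the upper limit of the particle problems we
use the relaxed limits of Barles \& Perthame \cite{BP}. Pointwise limits do
not detect the term $\theta^2_\mu$. The lower limit is therefore taken in
$L^2$ and uses the Dirichlet form, an idea of Kipnis, Olla \& Varadhan
\cite{KOV}. The new estimate at this point is Lemma \ref{l.hardy}, a
many-particle Hardy inequality proved by the classical vector field method,
for which see \cite{HHLT}.

We also rely on the theory of the Cauchy transform: Melnikov's curvature
identity \cite{Me}, the rectifiability theorem of David and L\'eger
\cite{Le}, and Tolsa's theorem on principal values \cite{To}. The quantity
$\frac{\pi^2}3\mu(\theta^2_\mu)$ appears in an identity of Tolsa \& Verdera
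\cite{TV}, which is a close relative of Proposition \ref{p.field}.

Section \ref{s.not} fixes the notation, and Section \ref{s.gas} defines the
action. In Section \ref{s.vis} we introduce viscosity solutions and obtain
them as limits of the particle system. Comparison is proved in Section
\ref{s.comp}, and the large deviation principle in Section \ref{s.ldp}. The
appendices contain the analysis of measures of finite curvature and the
counterexample for large $\beta$.

\section{Notations}\label{s.not}

We identify $\R^2$ with $\C$, so $z\cdot\zeta=\Re(z\bar\zeta)$, and set
$K(z):=z/|z|^2$. The set $\cP$ of probability measures on $\C$ carries the
weak topology, with convergence written $\wto$. We write $\mu(f)$ for
$\int f\d\mu$, and set $m(\mu):=\mu(|z|^2)$ and $\cP_2:=\{m<\infty\}$. The
measures with bounded density and compact support form the set $\cP_b$.
We fix a smooth probability density $\rho(x+iy)=\rho^1(x)\rho^1(y)$
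supported in the unit disc. Its rescaling is
$\rho_\eps:=\eps^{-2}\rho(\cdot/\eps)$, and $\mu^\eps:=\mu*\rho_\eps$.

With $\mathfrak F$ the unitary Fourier transform, let
$$
\varrho^2(\eta):=\int(1+|\xi|^2)^{-4}\,|\mathfrak F(\eta)(\xi)|^2\,\d\xi .
$$
This norm is bounded on $\cP$ and metrizes weak convergence. The linear
derivative of $\frac12\varrho^2(\mu-\nu)$ in $\mu$ is
$p=(1-\Delta)^{-4}(\mu-\nu)$, and
\begin{equation}\label{e.sob}
\|p\|_{C^2}\le C\|p\|_{H^4}=C\varrho(\mu-\nu);
\end{equation}
see \cite[Lemmas 5.1 and A.1]{SY}. The energies are
$$
\cE(\mu):=-\frac12\iint\log|z-\zeta|\,\d\mu\,\d\mu,\qquad
\Lambda(\mu):=\cE(\mu)+\frac12m(\mu),
$$
with $\Lambda=\infty$ off $\cP_2$. The functional $\Lambda$ is lower
semicontinuous and $\Lambda\ge m/4-C$, so its sublevel sets are compact.
If $\Lambda(\mu)$ and $\Lambda(\nu)$ are finite and $\eta=\mu-\nu$, then
\begin{equation}\label{e.h1}
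\cE(\eta)=\pi\int|\xi|^{-2}|\mathfrak F(\eta)|^2\,\d\xi
=\frac1{4\pi}\|K*\eta\|_{L^2}^2 .
\end{equation}
On $\cP_2$ we have $\cE(\mu^\eps)\le\cE(\mu)$ and
$\cE(\mu^\eps)\to\cE(\mu)$.

The Menger curvature $c(z_1,z_2,z_3)$ is the inverse radius of the circle
through three points. It equals twice the sine of any angle of the triangle,
divided by the opposite side. Divided differences are denoted by
$$
f[z_1,z_2]:=\frac{f(z_1)-f(z_2)}{z_1-z_2},\qquad
f[z_1,z_2,z_3]:=\frac{f[z_1,z_2]-f[z_1,z_3]}{z_2-z_3}
=\sum_i\frac{f(z_i)}{\prod_{j\ne i}(z_i-z_j)} .
$$
All three are set to zero when two points coincide. Let
$c^2(\mu_1,\mu_2,\mu_3)$ be the integral of $c^2$ against the product
measure, $c^2(\mu):=c^2(\mu,\mu,\mu)$, and
$$
M\mu(z):=\sup_{r>0}\frac{\mu(B(z,r))}r,\qquad
\cR(\mu):=c^2(\mu)+\mu\big((M\mu)^2\big),\qquad
\cD:=\{\mu\in\cP:\cR(\mu)<\infty\}.
$$
Balls are open, so $\cR$ is lower semicontinuous. Elements of $\cD$ have no
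atoms. When the limit exists, the Cauchy transform, the field and the force
are
$$
C_\mu(z):=\lim_{\eps\downarrow0}\int_{|z-\zeta|>\eps}\frac{\mu(\d\zeta)}{z-\zeta},
\qquad E_\mu:=\overline{C_\mu},\qquad F_\mu(z):=E_\mu(z)-z .
$$

Let $\Omega_N$ be the set of $\bz\in\C^N$ with distinct entries, and
$\mu_\bz$ the empirical measure of $\bz$. Put
\begin{gather*}
w_i:=\frac1N\sum_{j\neq i}\frac1{z_i-z_j},\qquad F^i:=\bar w_i-z_i,\qquad
\Lambda_N:=-\frac1{2N^2}\sum_{i\ne j}\log|z_i-z_j|+\frac12m(\mu_\bz),\\
D_N:=\frac1N\sum_i|w_i|^2,\qquad
\Gamma_N:=\frac1N\sum_i|F^i|^2=D_N+m(\mu_\bz)-1+\frac1N .
\end{gather*}
Then $N\nabla_i\Lambda_N=-F^i$, $\Delta\Lambda_N=2$ and
$\Lambda_N\ge m(\mu_\bz)/4-C$. Truncating the logarithm shows that
$\liminf\Lambda_N(\bz^N)\ge\Lambda(\mu)$ whenever $\mu_{\bz^N}\wto\mu$.

Melnikov's identity \cite{Me} states that $c^2(z_1,z_2,z_3)$ is the sum of
$1/((z_i-z_j)\overline{(z_i-z_k)})$ over the six permutations. Hence
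\begin{equation}\label{e.mel}
D_N=\frac1{N^3}\sum_{i\ne j}\frac1{|z_i-z_j|^2}+\frac16c^2(\mu_\bz),
\qquad \mu(|C_\mu|^2)=\frac16c^2(\mu),
\end{equation}
where the second formula is for finite measures with bounded density.

\section{The gas and its action}\label{s.gas}

Set $a_N:=\beta N^2$ and $\sigma_N:=1/(\beta N)$. The process
$\Lambda_N(Z_t)-2\sigma_Nt$ is a local supermartingale, and $\Lambda_N$ has
compact sublevel sets in $\Omega_N$. So the solution of \eqref{e.sde} never
leaves $\Omega_N$. Let $\bP$ be its law on $[0,T]$, and $\bW$ the law of
$Z_0+\sqrt{2\sigma_N}W$. By the formulas of Girsanov and It\^o,
\begin{equation}\label{e.gir}
\frac{\d\bP}{\d\bW}=\exp\Big(-a_N\Big[\frac{\Lambda_N(Z_T)-\Lambda_N(Z_0)}2
+\int_0^T\Big(\frac14\Gamma_N(Z_t)-\sigma_N\Big)\d t\Big]\Big).
\end{equation}
As in \cite{HC}, the initial data are taken to be well prepared.

\begin{assumption}\label{a.main}
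The initial configurations $\bz^N\in\Omega_N$ are deterministic,
$\mu_{\bz^N}\wto\mu_*$ for some $\mu_*\in\cP_b$, and
$\Lambda_N(\bz^N)\to\Lambda(\mu_*)$.
\end{assumption}

For $\kappa\in[0,1]$ and $\mu\in\cD$, let
$$
S(\mu):=\frac{\pi^2}3\mu(\theta_\mu^2),\qquad
D_\kappa(\mu):=\mu(|C_\mu|^2)+\kappa S(\mu),\qquad
\Gamma_\kappa(\mu):=D_\kappa(\mu)+m(\mu)-1 .
$$
Off $\cD$ we set $D_\kappa=\Gamma_\kappa=\infty$. The next result, proved in
Appendix \ref{app.A}, justifies these definitions. It says that across a
thickened curve the normal field is uniformly distributed between its two
boundary values.

\begin{proposition}\label{p.field}
Let $\mu\in\cD$, and let $X\sim\mu$ and $Y\sim\rho$ be independent.
\begin{enumerate}
\item[(i)] $C_\mu$ and $\theta_\mu$ exist $\mu$-a.e. There are a Borel
function $\tau$ with $|\tau|=1$, and a random variable $U$, uniform on
$[-1,1]$ and independent of $X$, such that as $\eps\downarrow0$,
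$$
C_{\mu^\eps}(X+\eps Y)\longrightarrow
C_\mu(X)-i\pi\theta_\mu(X)\bar\tau(X)\,U\qquad\text{in }L^2 .
$$
In particular $D_1(\mu^\eps)=\frac16c^2(\mu^\eps)\to D_1(\mu)$.
\item[(ii)] $D_1(\mu^\eps)\le C\cR(\mu)$ and $\cR(\mu)\le CD_1(\mu)$. If
$\nu\in\cP$ and $\nu\le a\mu$, then $D_1(\nu)\le a^3D_1(\mu)$.
\end{enumerate}
Moreover, if $N\to\infty$ along a sequence of configurations with $D_N$
bounded, then every weak limit of their empirical measures is in $\cD$.
\end{proposition}

For $\mu\in\cD\cap\cP_2$, symmetrization gives
$\mu^\eps(zC_{\mu^\eps})=\frac12$, and then $\mu(zC_\mu)=\frac12$ by (i).
Thus $\Gamma_\kappa(\mu)=\mu(|F_\mu|^2)+\kappa S(\mu)$, as in the
Introduction.

We next write $D_\kappa$ as a supremum of polynomials in $\mu$. For
$f,h\in C_c^\infty(\C;\C)$, define
$$
\Psi_{f,h}(\mu):=\Re\Big[\frac13\int f[z_1,z_2,z_3]\,\d\mu^{\otimes3}
+\int(\bar h-fh)[z_1,z_2]\,\d\mu^{\otimes2}+\mu(fh^2-|h|^2)\Big].
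$$

\begin{lemma}\label{l.dual}
We have $|\Psi_{f,h}(\mu)|\le C_{f,h}(1+c^2(\mu))^{1/2}$. If
$\mu_k\wto\mu\in\cD$ with $c^2(\mu_k)$ bounded, then
$\Psi_{f,h}(\mu_k)\to\Psi_{f,h}(\mu)$. For $\mu\in\cD$,
\begin{equation}\label{e.pair}
\mu(fC_\mu)=\frac12\int f[z_1,z_2]\,\d\mu^{\otimes2}\quad(f\in C^1_c),
\qquad
D_\kappa(\mu)=\sup_{|f|\le\kappa,\ h}\Psi_{f,h}(\mu).
\end{equation}
For $\kappa\in(0,1]$, $\Gamma_\kappa$ is lower semicontinuous on $\cP$.
\end{lemma}

\begin{proof}
Label three points so that $|z_2-z_3|$ is the longest side, and subtract
from $f$ its first order Taylor polynomial at $z_1$. The second divided
difference of the remainder is at most $C\|D^2f\|_\infty$. Those of $1$ and
$z$ vanish, and that of $\bar z$ has modulus $c$. Hence
$|f[z_1,z_2,z_3]|\le C_f(1+c)$. This gives the first bound, and also uniform
integrability along $\mu_k$. The integrands are continuous off the
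diagonals, which are null for $\mu\in\cD$. So each integral in $\Psi_{f,h}$
converges.

For the bounded density $\mu^\eps$, symmetrization yields
$$
\mu^\eps(fC_{\mu^\eps})=\frac12\int f[z_1,z_2]\,\d(\mu^\eps)^{\otimes2},\qquad
\mu^\eps(fC^2_{\mu^\eps})=\frac13\int f[z_1,z_2,z_3]\,\d(\mu^\eps)^{\otimes3}.
$$
Let $\eps\downarrow0$ and use Proposition \ref{p.field}, with $\E U=0$ and
$\E U^2=1/3$. We obtain the first identity in \eqref{e.pair}, and
$$
\Psi_{f,h}(\mu)=\int\Big(|C_\mu|^2-|C_\mu-h|^2
+\Re\Big[f(C_\mu-h)^2-\frac{\pi^2}3f\bar\tau^2\theta_\mu^2\Big]\Big)\d\mu .
$$
For $|f|\le\kappa\le1$ this is at most $D_\kappa(\mu)$. It tends to
$D_\kappa(\mu)$ when $h\to C_\mu$ in $L^2(\mu)$ and $f\to-\kappa\tau^2$
$\mu$-a.e. Finally, if $\kappa>0$ and $\mu_k\wto\mu$ with $D_\kappa(\mu_k)$
bounded, then $\cR(\mu_k)$ is bounded and $\mu\in\cD$. Lower semicontinuity
now follows from \eqref{e.pair}.
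\end{proof}

A \emph{path} is a weakly continuous curve $(\mu_t)$ in $\cP_2$ together
with a velocity $b$, such that $\partial_t\mu+\dv(b\mu)=0$ and
$\int\mu_t(|b_t|^2)\d t<\infty$. For $\kappa\in(0,1]$ and
$\mu\in C([0,T];\cP)$, set
$$
I_\kappa(\mu):=\inf_b\ \frac14\int_0^T
\big[\mu_t(|b_t-F_{\mu_t}|^2)+\kappa S(\mu_t)\big]\d t
$$
if $\mu_0=\mu_*$, $\int_0^T\Gamma_1(\mu_t)\d t<\infty$ and $\mu$ admits a
velocity. Otherwise $I_\kappa(\mu):=\infty$.

\begin{corollary}\label{c.rate}
Along a path with $\int\Gamma_1(\mu_t)\d t<\infty$ and finite initial
energy, $\Lambda(\mu_t)$ is absolutely continuous with derivative
$-\mu_t(b_t\cdot F_{\mu_t})$. Consequently, if $\mu_0=\mu_*$,
\begin{equation}\label{e.rate2}
I_\kappa(\mu)=\inf_b\ \frac14\int_0^T\big[\mu_t(|b_t|^2)+\Gamma_\kappa(\mu_t)\big]\d t
+\frac{\Lambda(\mu_T)-\Lambda(\mu_*)}2 ,
\end{equation}
and $I_\kappa$ has compact sublevel sets.
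\end{corollary}

\begin{proof}
The derivative of $\cE(\mu_t^\eps)$ is
$-\E[b_t(X)\cdot E_{\mu^\eps_t}(X+\eps Y)]$ with $X\sim\mu_t$. By
Proposition \ref{p.field} it converges to $-\mu_t(b_t\cdot E_{\mu_t})$, and
it is dominated by $\mu_t(|b_t|^2)+CD_1(\mu_t)$. This proves the first
claim. Expanding the square gives \eqref{e.rate2}, since
$\kappa\Gamma_1\le\Gamma_\kappa\le\Gamma_1$. Each term of \eqref{e.rate2} is
lower semicontinuous and bounded below, and a bound on the first term gives
compactness.
\end{proof}

\begin{example}\label{ex.semi}
The semicircle law $\mu_{sc}=\pi^{-1}\sqrt{2-x^2}\,\d x$ on the real axis
has $F_{\mu_{sc}}=0$ on its support, and $S(\mu_{sc})=1/2$. Resting at
$\mu_{sc}$ is free for the quadratic action, but $I_1$ charges $1/8$ per
unit time. The uniform law on an ellipse with semi-axes $r_1,r_2$ has
$D_1=2/(r_1+r_2)^2$. So $\mu_{sc}$ is reached from the circular law at
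finite cost, and the term $S$ cannot be omitted.
\end{example}

For bounded continuous functions $\ell$ on $[0,T]\times\cP$ and $g$ on
$\cP$, the value function is
$$
V_\kappa(t,\mu):=\inf\Big\{\int_t^T\Big[\ell(s,\mu_s)+\frac14\mu_s(|b_s|^2)
+\frac14\Gamma_\kappa(\mu_s)\Big]\d s+g(\mu_T)+\frac12\Lambda(\mu_T)\Big\},
$$
where the infimum is over all paths with $\mu_t=\mu$.

\section{Viscosity Solutions}\label{s.vis}

\begin{definition}
A \emph{test function} is a finite sum
$$
\varphi(t,\mu)=\mu(p^0(t,\cdot))+\sum_jc_j\,\varrho^2(\mu-\nu_j),
\qquad c_j\in\R,\quad\nu_j\in\cP,
$$
where $p^0$ is $C^1$, $\nabla p^0$ is bounded and uniformly continuous, and
$|\partial_tp^0|\le C(1+|z|)$.
\end{definition}

Energy may be lost in a weak limit. We therefore let subsolutions depend on
the energy as a separate variable, in the locally compact space
$$
\cX:=\{(\mu,\lambda)\in\cP\times\R\ :\ \lambda\ge\Lambda(\mu)\}.
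$$
We abbreviate $u(t,\mu,\Lambda(\mu))$ to $u(t,\mu)$.

\begin{definition}\label{d.vis}
An upper semicontinuous $u:[0,T]\times\cX\to[-\infty,\infty)$ with
$u\le\lambda/2+C$ is a \emph{subsolution} of \eqref{e.hj} if the following
holds. Let $\psi=\varphi(t,\mu)+B(t)\lambda$, where $\varphi$ is a test
function and $B>1/2$ is $C^1$. At any finite local maximum of $u-\psi$ with
$t\in[0,T)$, we have $\mu\in\cD$ and, with $p=\partial_\mu\varphi(t,\mu)$,
\begin{equation}\label{e.sub}
-\partial_t\psi+\mu(|\nabla p|^2)-2B\mu(F_\mu\cdot\nabla p)
+\big(B^2-\tfrac14\big)\Gamma_\kappa(\mu)\le\ell(t,\mu).
\end{equation}

A lower semicontinuous $w:[0,T]\times\cP\to(-\infty,\infty]$ with
$w\ge\Lambda/2-C$ is a \emph{supersolution} of \eqref{e.hj} if, for each
bounded test function $\varphi$, at any finite global minimum of $w-\varphi$
with $t\in[0,T)$,
\begin{equation}\label{e.super}
-\partial_t\varphi+\mu(|\nabla p|^2)\ge\ell(t,\mu)+\tfrac14\Gamma_\kappa(\mu).
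\end{equation}
\end{definition}

Inequality \eqref{e.sub} results from inserting $\varphi+B\Lambda$ into
\eqref{e.hj}, with $\Gamma_\kappa$ as the squared slope of $\Lambda$. Since
$B>1/2$, it is weakest for $\kappa=0$.

In the rest of this section $\ell$ is bounded, and Lipschitz in $t$ and in
the norm $\varrho$. Set
$$
v_N(t,\bz):=-\frac1{a_N}\log\E\Big[e^{-a_N\int_t^T\ell(s,\mu^N_s)\d s}\,\Big|\,Z_t=\bz\Big],
\qquad y_N:=v_N+\frac12\Lambda_N .
$$
Then $|v_N|\le\|\ell\|_\infty(T-t)$. By the Feynman--Kac formula and
interior parabolic regularity, $y_N$ is a classical solution on
$[0,T)\times\Omega_N$ of
\begin{equation}\label{e.hjN}
-\partial_ty_N-\sigma_N\Delta y_N+N|\nabla y_N|^2
=\ell(t,\mu_\bz)+\tfrac14\Gamma_N-\sigma_N .
\end{equation}

\begin{proposition}\label{p.sub}
Let $u(t,\mu,\lambda)$ be the largest limit point of $y_N(t_N,\bz_N)$ over
all subsequences with $(t_N,\mu_{\bz_N},\Lambda_N(\bz_N))\to(t,\mu,\lambda)$,
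and $-\infty$ if there are none. Then $u$ is a subsolution with $\kappa=0$,
and $u(T,\mu)\le\Lambda(\mu)/2$.
\end{proposition}

\begin{proof}
The semicontinuity and the bounds are immediate. Let
$(t_0,\mu_0,\lambda_0)$ be a finite local maximum of $u-\psi$. Make it
strict by adding $(t-t_0)^2+\varrho^2(\mu-\mu_0)+(\lambda-\lambda_0)^2$ to
$\psi$. Define $\psi_N(t,\bz)$ by evaluating $\psi$ at
$(t,\mu_\bz,\Lambda_N(\bz))$, with $p^0$ mollified in $z$ at scale
$N^{-1/2}$. Configurations with bounded $\Lambda_N$ form a compact subset of
$\Omega_N$, and their empirical measures are tight. Hence, along a
subsequence, $y_N-\psi_N$ has local maxima at points where
$(t,\mu_\bz,\Lambda_N)\to(t_0,\mu_0,\lambda_0)$.

At these points $\sigma_N\Delta\psi_N=o(1)(1+\Gamma_N)$ and
$N\nabla_i\psi_N=\nabla p_N(z_i)-B_NF^i$, where $\nabla p_N\to\nabla p$
uniformly and $B_N\to B(t_0)$. By \eqref{e.hjN},
$$
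-\partial_t\psi_N+\mu_\bz(|\nabla p_N|^2)-\frac{2B_N}N\sum_iF^i\cdot\nabla p_N(z_i)
+\big(B_N^2-\tfrac14-o(1)\big)\Gamma_N\le\ell+o(1).
$$
This also holds at $t=0$, where $\partial_t(y_N-\psi_N)\le0$. It follows
that $\Gamma_N$ is bounded, so $\mu_0\in\cD$. By symmetrization and
\eqref{e.pair}, the measures $\frac1N\sum_iF^i\delta_{z_i}$ converge to
$F_{\mu_0}\mu_0$ against $C^1_c$ functions. By tightness and the bound on
$\Gamma_N$, they converge against bounded continuous functions, and
$\liminf\Gamma_N\ge\mu_0(|F_{\mu_0}|^2)=\Gamma_0(\mu_0)$. This gives
\eqref{e.sub}.
\end{proof}

Charges placed exactly on a line feel no normal force, so $D_N$ alone does
not control $D_1$ with the right constant. The missing part is supplied by
the noise. Let $\kappa(\beta)$ be the largest $\kappa\in(0,1]$ with
$\beta^2\kappa^2\le4(1+\kappa)$. Thus $\kappa(\beta)=1$ exactly when
$\beta\le2\sqrt2$.

\begin{lemma}\label{l.hardy}
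Let $f,h\in C_c^\infty(\C;\C)$ with $|f|\le\kappa(\beta)$. There is
$C=C(f,h,\beta)$ such that for every real $\Phi\in C^1_c(\Omega_N)$,
$$
\int\Big(\frac4{\beta^2N^3}|\nabla\Phi|^2+D_N\Phi^2\Big)\d\bz\ \ge\
\int\Big(\Psi_{f,h}(\mu_\bz)-\frac CN(1+D_N)\Big)\Phi^2\,\d\bz .
$$
\end{lemma}

\begin{proof}
Write $f_i=f(z_i)$, $e_i=w_i-h(z_i)$ and
$P=N^{-3}\Re\sum_{i\ne j}f_i\,(z_i-z_j)^{-2}$. Expanding $w_i^2$ and
symmetrizing, we find
\begin{equation}\label{e.psiN}
\Psi_{f,h}(\mu_\bz)=D_N-\frac1N\sum_i\big(|e_i|^2-\Re(f_ie_i^2)\big)-P .
\end{equation}
For any locally Lipschitz vector field $A$ on $\Omega_N$, expanding
$\int|\nabla\Phi+A\Phi|^2\ge0$ gives
$\int|\nabla\Phi|^2\ge\int(\dv A-|A|^2)\Phi^2$. We choose
$$
A_i:=\frac{\beta^2N}8\big(f_ie_i-|f_i|\bar e_i\big).
$$
Recall that $\dv A=2\Re\sum_i\partial_{z_i}A_i$. On $\Omega_N$ we have
$\partial_{z_i}w_i=-N^{-1}\sum_{j\ne i}(z_i-z_j)^{-2}$ and
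$\partial_{z_i}\bar w_i=0$. The derivatives that fall on $f$, $|f|$ or $h$
contribute at most $CN\sum_i(1+|w_i|)$. Therefore
$$
\frac4{\beta^2N^3}\big(\dv A-|A|^2\big)\ \ge\
-P-\frac{\beta^2}{16N}\sum_i\big|f_ie_i-|f_i|\bar e_i\big|^2-\frac CN(1+D_N).
$$
By \eqref{e.psiN}, it remains to check that
$\frac{\beta^2}{16}|f_ie_i-|f_i|\bar e_i|^2\le|e_i|^2-\Re(f_ie_i^2)$.
Write $f_i=|f_i|\omega^2$ with $|\omega|=1$, and let $x,y$ be the real and
imaginary parts of $\omega e_i$. The inequality becomes
$$
\frac{\beta^2}4|f_i|^2y^2\le(1-|f_i|)x^2+(1+|f_i|)y^2,
$$
which holds because $|f_i|\le\kappa(\beta)$.
\end{proof}

\begin{proposition}\label{p.super}
Under Assumption \ref{a.main}, there is a supersolution $w$ with
$\kappa=\kappa(\beta)$ such that $w(T,\cdot)\ge\Lambda/2$ and
$w(0,\mu_*)\le\liminf_Ny_N(0,\bz^N)$.
\end{proposition}

\begin{proof}
We work along a subsequence that realizes the lower limit.

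\step1{Construction}
Set $G:=e^{-a_Ny_N}$, and let $Q_N$ be the image of $G^2\,\d t\,\d\bz$ under
$(t,\bz)\mapsto(t,\mu_\bz)$. Since $\Lambda_N\ge m/4-C$, for each $\delta>0$
and large $N$ we have
\begin{equation}\label{e.vol}
\int e^{-\delta a_N\Lambda_N}\d\bz\le e^{C\delta a_N}.
\end{equation}
So the $Q_N$ are exponentially tight and have mass at most $e^{Ca_N}$. Their
mass is at least $e^{-Ca_N}$, by Jensen's inequality on a unit cube. An
exponentially tight sequence has a subsequence that satisfies a large
deviation principle with a good rate function \cite[Lemma 4.1.23]{DZ}. We
apply this after normalization, and let $w$ be the resulting rate function
of $Q_N$ at speed $2a_N$. Splitting
$\Lambda_N=(1-\delta)\Lambda_N+\delta\Lambda_N$ and using \eqref{e.vol} on
small balls, we get $w(t,\mu)\ge\Lambda(\mu)/2-\|\ell\|_\infty(T-t)$.

\step2{Initial value}
By \eqref{e.gir}, the Markov property and $\Gamma_N\ge0$,
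$$
G(0,\bz^N)\le e^{Ca_Nt}\,\E\,G(t,\bz^N+\sqrt{2\sigma_N}W_t).
$$
Average this over $t\in[s,2s]$. For large $N$, the empirical measure on the
right leaves the ball $O_r:=\{\varrho(\cdot-\mu_*)\le r\}$ with probability
at most $2^Ne^{-a_Nr^2/(Cs)}$, and $G\le e^{Ca_N}$. On $O_r$ we use the
Cauchy--Schwarz inequality, noting that the Gaussian density has $L^2$ norm
$e^{O(N\log N)}$. Hence
$$
G(0,\bz^N)\le e^{Ca_Ns+o(a_N)}
\Big(Q_N([0,2s]\times O_r)^{1/2}+e^{a_N(C-r^2/(Cs))}\Big).
$$
Letting $N\to\infty$, then $s\downarrow0$ and $r\downarrow0$, gives
$w(0,\mu_*)\le\lim y_N(0,\bz^N)$.

\step3{Viscosity property}
Let $w-\varphi$ have a minimum at $(t_0,\mu_0)$ with $t_0<T$. Make it strict
by subtracting $(t-t_0)^2+\varrho^2(\mu-\mu_0)$ from $\varphi$. Put
$\Phi:=e^{a_N\varphi(t,\mu_\bz)}G$, and let $\langle\cdot\rangle$ be the
average with respect to $\Phi^2\d t\,\d\bz$, normalized to mass one. By
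Varadhan's lemma, the law of $(t,\mu_\bz)$ under this average converges to
the point mass at $(t_0,\mu_0)$.

By \eqref{e.hjN},
$\partial_tG+\sigma_N\Delta G=a_N(\ell+\frac14\Gamma_N-\sigma_N)G$.
Multiply by $\zeta^2e^{2a_N\varphi}G$, where $\zeta\in C_c^\infty(\Omega_N)$,
and integrate by parts. As $\sigma_N/a_N=\beta^{-2}N^{-3}$, we get
\begin{align*}
\frac1{2a_N}\frac{\d}{\d t}\int(\zeta\Phi)^2
={}&\int\Big[\frac{|\nabla(\zeta\Phi)|^2}{\beta^2N^3}
+\Big(\frac{\Gamma_N}4+\ell-\sigma_N+\partial_t\varphi\Big)(\zeta\Phi)^2\Big]\\
&-N\int\big|\zeta\nabla_\bz\varphi+a_N^{-1}\nabla\zeta\big|^2\Phi^2 .
\end{align*}
Here $N|\nabla_\bz\varphi|^2=\mu_\bz(|\nabla p|^2)$. We either drop the
first term on the right or estimate it by Lemma \ref{l.hardy}. We then
integrate against a smooth $\omega(t)\in[0,1]$ that equals one near
$[0,t_0]$ and vanishes near $T$. The boundary term at $t=0$ is nonpositive,
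so the left side contributes at most $Ca_N^{-1}\iint\Phi^2$.

Take $\zeta=\zeta_0(\Lambda_N-k)$ for a fixed cutoff $\zeta_0$, and let
$k\to\infty$. The terms with $\nabla\zeta$ vanish in the limit. Indeed
$|\nabla\Lambda_N|^2e^{-a_N\Lambda_N}$ is integrable, its singularities
being of order $|z_i-z_j|^{\beta-2}$. We arrive at
\begin{equation}\label{e.avg}
\Big\langle\omega\Big[\tfrac14Y_N+\ell+\partial_t\varphi
-\mu_\bz(|\nabla p|^2)\Big]\Big\rangle\le o(1),
\end{equation}
both for $Y_N=\Gamma_N$ and for
$Y_N=\Psi_{f,h}(\mu_\bz)+m(\mu_\bz)-1-C(1+D_N)/N$.

The first choice shows that $\langle\omega D_N\rangle$ is bounded. So
$\mu_0$ is a limit of empirical measures with bounded $D_N$, and
$\mu_0\in\cD$. By Lemma \ref{l.dual} and \eqref{e.mel},
$\omega\Psi_{f,h}(\mu_\bz)$ converges in probability to
$\Psi_{f,h}(\mu_0)$ and is bounded in $L^2$. The second choice and the lower
semicontinuity of $m$ now give, at $(t_0,\mu_0)$,
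$$
-\partial_t\varphi+\mu_0(|\nabla p|^2)\ge
\ell+\tfrac14\big(\Psi_{f,h}(\mu_0)+m(\mu_0)-1\big).
$$
The supremum over $h$ and $|f|\le\kappa(\beta)$ is \eqref{e.super}.
\end{proof}

\section{Comparison}\label{s.comp}

\begin{theorem}\label{t.compare}
Let $\ell$ and $g$ be bounded and continuous.
\begin{enumerate}
\item[(a)] If $u$ is a subsolution for some $\kappa\in[0,1]$ and
$u(T,\mu)\le g(\mu)+\Lambda(\mu)/2$ on $\cP_b$, then $u\le V_1$ on
$[0,T]\times\cP_b$.
\item[(b)] If $w$ is a supersolution for some $\kappa\in(0,1]$ and
$w(T,\cdot)\ge g+\Lambda/2$, then $w\ge V_\kappa$ on $[0,T]\times\cP_2$.
\end{enumerate}
In particular, for $\kappa=1$ we have $u\le w$ on $[0,T]\times\cP_b$.
\end{theorem}

We first recall the estimate behind the modulated energy method
\cite{Du,Se}.

\begin{lemma}\label{l.comm}
Let $b\in C^1_c(\C;\C)$ and $\eta=\mu-\nu$, with $\Lambda(\mu)$ and
$\Lambda(\nu)$ finite. For a universal constant $c_0$,
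$$
\Big|\frac12\iint(b(z)-b(\zeta))\cdot K(z-\zeta)\,\d\eta\,\d\eta\Big|
\le c_0\|\nabla b\|_\infty\,\cE(\eta).
$$
\end{lemma}

\begin{proof}
For $\eta^\eps$ the expression equals $\eta^\eps(b\cdot e)$ with
$e=K*\eta^\eps$. Since
$2\pi\eta^\eps e=\dv(e\otimes e-\frac12|e|^2\mathrm{Id})$, the bound follows
from an integration by parts and \eqref{e.h1}. Also
$\cE(\eta^\eps)\le\cE(\eta)$ by \eqref{e.h1}. The integrand is bounded and
continuous off the diagonal, and $\mu,\nu$ have no atoms. So we may let
$\eps\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.compare}]
Steps 1--4 prove (a), for which we may take $\kappa=0$. Steps 5--7 prove
(b).

\step1{Penalization in $\dot H^{-1}$}
Let $t\mapsto b_t$ be continuous in $C^1$, with supports in a fixed disc.
Let $(\nu_t)$ be the image under its flow of a measure
$\nu_{t_1}\in\cP_b$. We claim that for $t_1<t_2\le T$,
\begin{equation}\label{e.dpp}
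u(t_1,\nu_{t_1})\le\int_{t_1}^{t_2}\Big[\ell(t,\nu_t)+\frac14\nu_t(|b_t|^2)
+\frac14\Gamma_1(\nu_t)\Big]\d t+u(t_2,\nu_{t_2}).
\end{equation}
We may assume that the left side is finite. Extend $b$ and $\nu$ to $[0,T]$.
The densities $\nu_t$ are uniformly bounded. Choose $\chi\in C_c^\infty$ so
that $q:=|z|^2/2-\chi$ is nonnegative and vanishes on an open disc
containing the supports of all $\nu_t$ and $b_t$. With
$h_t:=-\log|\cdot|*\nu_t$, set
$$
\Pi(t,\mu,\lambda):=\lambda-\mu(h_t+\chi)+\cE(\nu_t)
=\cE(\mu-\nu_t)+\mu(q)+\big(\lambda-\Lambda(\mu)\big).
$$
This function is nonnegative and continuous on $[0,T]\times\cX$, and has
compact sublevel sets. It vanishes exactly when
$(\mu,\lambda)=(\nu_t,\Lambda(\nu_t))$.

The field $\alpha_t:=b_t-E_{\nu_t}+\nabla\chi$ is bounded and jointly
continuous. It equals $b_t-F_{\nu_t}$ on the support of $\nu_t$. For
$\eps,\gamma>0$, let
\begin{gather*}
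L(t):=\ell(t,\nu_t)+\tfrac14\nu_t(|\alpha_t|^2)+\gamma,\qquad
A(t):=\eps^{-1}\exp\big(c_0\|\nabla b\|_\infty(T-t)\big),\\
\psi:=\frac\lambda2+A(t)\,\Pi(t,\mu,\lambda)+\int_t^{t_2}L(s)\,\d s .
\end{gather*}
Then $\psi$ is admissible in Definition \ref{d.vis}, with $B=A+\frac12$ and
$\nabla p=A(E_{\nu_t}-\nabla\chi)$. The function $u-\psi$ attains its
maximum over $[0,t_2]\times\cX$ at some $(t,\mu,\lambda)$. Comparison with
the point $(t_1,\nu_{t_1},\Lambda(\nu_{t_1}))$ shows that $\Pi\le C\eps$
there.

\step2{Estimation}
Suppose that $t<t_2$, and put $e:=E_\mu-E_{\nu_t}-\nabla q$. Then
$\nabla p-BF_\mu=-Ae-\frac12F_\mu$ and $F_\mu=e+b_t-\alpha_t$. The last
three terms on the left of \eqref{e.sub} add up to
$$
\mu\big(|Ae+\tfrac12F_\mu|^2\big)-\tfrac14\mu(|F_\mu|^2)
=(A^2+A)\mu(|e|^2)+A\mu\big((b_t-\alpha_t)\cdot e\big)
\ge A\mu(b_t\cdot e)-\tfrac14\mu(|\alpha_t|^2).
$$
The continuity equation gives
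$\partial_t\Pi=\nu_t(b_t\cdot K*(\mu-\nu_t))$, and $b_t\cdot\nabla q=0$.
By \eqref{e.pair}, $\mu(b_t\cdot e)-\partial_t\Pi$ is therefore the
expression in Lemma \ref{l.comm} with $\eta=\mu-\nu_t$. It is at least
$-c_0\|\nabla b\|_\infty\Pi$, which is compensated by the term $-A'\Pi$.
Hence \eqref{e.sub} yields
$$
L(t)\le\ell(t,\mu)+\tfrac14\mu(|\alpha_t|^2).
$$
This is impossible for small $\eps$, because $\Pi\le C\eps$ and $\gamma>0$.
So $t=t_2$. Let $\eps\downarrow0$ using upper semicontinuity, and then let
$\gamma\downarrow0$. We obtain
$$
(u-\tfrac12\Lambda)(t_1,\nu_{t_1})\le
\int_{t_1}^{t_2}\big[\ell(t,\nu_t)+\tfrac14\nu_t(|b_t-F_{\nu_t}|^2)\big]\d t
+(u-\tfrac12\Lambda)(t_2,\nu_{t_2}),
$$
and this is \eqref{e.dpp} by Corollary \ref{c.rate}.

On a set of measures with a common density bound and a common compact
support, $\Lambda$ and $\Gamma_1$ are bounded and weakly continuous. So
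$u(t,\cdot)$ is upper semicontinuous on such a set. By approximation in
time, \eqref{e.dpp} extends to all $b\in L^2(t_1,t_2;C^1)$ supported in a
fixed disc.

\step3{Initial layer}
Fix $t_0<T$ and $\mu\in\cP_b$. We claim that for small $s,\eps>0$,
\begin{equation}\label{e.layer}
u(t_0,\mu)\le u(t_0+2s,\mu^\eps)+C(s+\eps^2/s),
\end{equation}
where $C$ depends only on $\mu$ and $\ell$. Let $f$ be smooth and
$1$-periodic with $|f|\le\eps$. Apply \eqref{e.dpp} on $[t_0,t_0+s]$ to the
shear $b(x,y)=(f(ky)/s,0)$, cut off outside a large disc. The shear
preserves the density bound, so the integral in \eqref{e.dpp} is at most
$C(s+\eps^2/s)$, uniformly in $k$ and $f$.

Since $\mu$ has a density, as $k\to\infty$ the endpoint converges to the
convolution of $\mu$, in the variable $x$, with the distribution of $f$ on a
period. We let this distribution tend to the first marginal of $\rho_\eps$.
The inequality survives both limits by upper semicontinuity. A second shear,
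in the variable $y$, proves \eqref{e.layer}.

\step4{General paths}
Take a path $(\mu_t,b_t)$ of finite cost for $V_1(t_0,\mu)$. By the
superposition principle \cite[Theorem 8.2.1]{AGS}, the $\mu_t$ are the
marginals of a law on integral curves of $b$. Condition this law on the
curves of kinetic energy at most $R$. They stay in a fixed disc, and their
probability $\pi_R$ tends to one. The new marginals are at most
$\mu_t/\pi_R$. By Proposition \ref{p.field}(ii) and dominated convergence,
the upper limit of the new costs is at most the old cost. So we may assume
that all $\mu_t$ are supported in one disc.

Reparametrize the path affinely on $[t_0+2s,T]$. This changes its cost by
$o(1)$ as $s\downarrow0$. For $\delta>0$, set
$$
\tilde b_t:=\frac{(b_t\mu_t)*\rho_\eps}{\mu_t^\eps+\delta},
$$
and let $\nu_t$ be the image of $\mu^\eps$ under the flow of $\tilde b$.
Then \eqref{e.dpp} applies to $(\nu,\tilde b)$. The function
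$\mu_t^\eps+\delta$ solves the continuity equation with velocity $\tilde b$,
so $\nu_t\le\mu_t^\eps+\delta$. Hence
$\nu_t(|\tilde b_t|^2)\le\mu_t(|b_t|^2)$ by Jensen's inequality. Also
$\nu_t\to\mu^\eps_t$ in $L^1$ as $\delta\downarrow0$, because both are
probability densities on a fixed disc. Combining \eqref{e.layer},
\eqref{e.dpp} and the terminal condition, we get
$$
u(t_0,\mu)\le C\Big(s+\frac{\eps^2}s\Big)+\int_{t_0+2s}^T
\Big[\ell(t,\mu^\eps_t)+\frac{\mu_t(|b_t|^2)+\Gamma_1(\mu^\eps_t)}4\Big]\d t
+g(\mu^\eps_T)+\frac{\Lambda(\mu_T^\eps)}2 .
$$
By Proposition \ref{p.field}, $D_1(\mu_t^\eps)$ converges to $D_1(\mu_t)$
and is dominated by $CD_1(\mu_t)$. Letting $\eps\downarrow0$ and then
$s\downarrow0$ proves (a).

\step5{Regular control problems}
Call a function cylindrical if it is a smooth function of $t$ and finitely
many integrals $\mu(f_j)$, $f_j\in C_c^\infty$, bounded together with its
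derivatives. These integrals generate the topology of $\cP$. The functions
$\ell+\Gamma_\kappa/4$ and $g+\Lambda/2$ are lower semicontinuous and
bounded below. So they are increasing limits of cylindrical functions
$\ell_n$ and $g_n$. For $\delta>0$, let
$$
v(t,\mu):=\inf_\alpha\int_t^T\Big[\ell_n(s,\mathrm{Law}(X_s))+\frac14\E|\alpha_s|^2\Big]\d s
+g_n(\mathrm{Law}(X_T)),
$$
where $\d X_s=\alpha_s\d s+\sqrt{2\delta}\,\d W_s$, $X_t\sim\mu$, and
$\alpha$ is adapted and square integrable. Up to scaling, this is the
problem of \cite{SY}, and cylindrical data satisfy their Assumption 3.1. By
\cite[Proposition 3.3 and Corollary 3.4]{SY}, $v$ is bounded and weakly
continuous on $[0,T]\times\cP_2$, and
\begin{equation}\label{e.lip}
|v(t,\mu)-v(t,\nu)|\le C_{n,\delta}\,\varrho(\mu-\nu).
\end{equation}
Moreover, for every bounded Lipschitz field $b$, as $s\downarrow0$,
\begin{equation}\label{e.vsub}
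v(t,\mu)\le v\big(t+s,(\mathrm{id}+sb)_\#\mu\big)
+s\big[\ell_n(t,\mu)+\tfrac14\mu(|b|^2)+C_n\delta\big]+o(s),
\end{equation}
with $C_n\ge1$ independent of $\delta$. To see this, use the control
$b(X_t)$ on $[t,t+s]$. Then use a nearly optimal control for the initial
state $X_t+sb(X_t)$ and the later increments of $W$. The state differs from
the nearly optimal one by an independent centered Gaussian with covariance
$2\delta s\,\mathrm{Id}$. This changes the cylindrical costs by at most
$C_n\delta s$.

\step6{Doubling the variables}
Put $\gamma:=2C_n\delta$, and suppose that $v-w-\gamma(T-t)$ is positive
somewhere. The function
$$
v(t,\mu)-w(r,\nu)-\gamma(T-t)
-\frac{(t-r)^2+\varrho^2(\mu-\nu)}{2\eps}-\eps\,m(\mu)
$$
is upper semicontinuous with compact superlevel sets. For small $\eps$ it
has a positive maximum, at a point $(t,\mu,r,\nu)$. There $|t-r|\to0$, and
$m(\nu)\le C$ because $w\ge\Lambda/2-C$. Comparing with $(t,\nu,r,\nu)$ and
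using \eqref{e.lip},
$$
\frac{\varrho^2(\mu-\nu)}{2\eps}+\eps\,m(\mu)\le
C_{n,\delta}\,\varrho(\mu-\nu)+C\eps .
$$
So $\varrho(\mu-\nu)/\eps$ and $m(\mu)$ stay bounded as $\eps\downarrow0$.
By \eqref{e.sob}, $p:=\eps^{-1}(1-\Delta)^{-4}(\mu-\nu)$ stays bounded in
$C^2$. Since $v(T,\cdot)\le w(T,\cdot)$, semicontinuity shows that $t,r<T$
for small $\eps$. We use \eqref{e.vsub} with $b=-2\nabla p$, and
\eqref{e.super} for $w$:
$$
\gamma-\frac{t-r}\eps+\mu(|\nabla p|^2)\le\ell_n(t,\mu)+C_n\delta+O(\eps),
\qquad
-\frac{t-r}\eps+\nu(|\nabla p|^2)\ge\ell_n(r,\nu).
$$
The functions $|\nabla p|^2$ are bounded in $C^1$, and along a subsequence
$\mu$ and $\nu$ have the same weak limit. So $(\mu-\nu)(|\nabla p|^2)\to0$.
Subtracting the two inequalities gives $\gamma\le C_n\delta$, a
contradiction. Hence $w\ge v-2C_n\delta T$.

\step7{Conclusion}
Choose $\delta=1/(nC_n)$, and fix $(t,\mu)$ with $w(t,\mu)<\infty$. By Step
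6, controls $\alpha^n$ that are optimal within $1/n$ are bounded in $L^2$.
The laws of the corresponding states are tight, and the noise vanishes as
$n\to\infty$. The marginals of a limit law form a path $(\mu_s,b_s)$ from
$\mu$, with $\int\mu_s(|b_s|^2)\d s\le\liminf\E\int|\alpha^n_s|^2\d s$ along
the subsequence. Since $\ell_n\ge\ell_k$ and $g_n\ge g_k$ for $n\ge k$,
$$
w(t,\mu)\ge\int_t^T\big[\ell_k(s,\mu_s)+\tfrac14\mu_s(|b_s|^2)\big]\d s+g_k(\mu_T).
$$
Monotone convergence in $k$ gives $w(t,\mu)\ge V_\kappa(t,\mu)$.
\end{proof}

\section{Large Deviations}\label{s.ldp}

\begin{theorem}\label{t.ldp}
Let $\beta,T>0$, and suppose that Assumption \ref{a.main} holds. For every
closed set $\mathcal C$ and every open set $\mathcal O$ in $C([0,T];\cP)$,
$$
\limsup_{N\to\infty}\frac{\log\bP(\mu^N\in\mathcal C)}{\beta N^2}
\le-\inf_{\mathcal C}I_{\kappa(\beta)},\qquad
\liminf_{N\to\infty}\frac{\log\bP(\mu^N\in\mathcal O)}{\beta N^2}
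\ge-\inf_{\mathcal O}I_1 .
$$
If $\beta\le2\sqrt2$, then $\mu^N$ satisfies the large deviation principle
with speed $\beta N^2$ and good rate function $I_1$. For every $\beta$, the
two rate functions agree on paths with $S(\mu_t)=0$ for a.e.\ $t$, and in
particular on paths of absolutely continuous measures.
\end{theorem}

\begin{proof}
Equip $\C^N$ with the norm $(\frac1N\sum|z_i|^2)^{1/2}$. Under $\bW$, the
$\frac14$-H\"older seminorm of $Z$ has mean $O(\sqrt{\sigma_N})$. By
Gaussian concentration it exceeds $R\ge1$ with probability at most
$e^{-a_NR^2/C}$, for large $N$. By \eqref{e.gir},
$\d\bP/\d\bW\le e^{Ca_N}$. So $\mu^N$ is exponentially tight, and every
subsequence has a further subsequence that satisfies the large deviation
principle with some good rate function $J$. It suffices to show that
$I_{\kappa(\beta)}\le J\le I_1$.

Let $\ell$ be bounded and Lipschitz, and $g=0$. Propositions \ref{p.sub}
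and \ref{p.super} and Theorem \ref{t.compare} give
$$
V_{\kappa(\beta)}(0,\mu_*)\le\liminf_Ny_N(0,\bz^N)\le
\limsup_Ny_N(0,\bz^N)\le V_1(0,\mu_*).
$$
Subtract $\Lambda(\mu_*)/2$, and write
$\hat\ell(\mu):=\int_0^T\ell(t,\mu_t)\d t$. By \eqref{e.rate2} and
Varadhan's lemma,
$$
\inf(\hat\ell+I_{\kappa(\beta)})\le\inf(\hat\ell+J)\le\inf(\hat\ell+I_1).
$$
These inequalities are stable under uniform limits in $\ell$. So they hold
for $\ell(t,\mu)=k\varrho(\mu-\bar\mu_t)$, with any
$\bar\mu\in C([0,T];\cP)$. All three rate functions have compact sublevel
sets, so the infima converge to their values at $\bar\mu$ as $k\to\infty$.
\end{proof}

At low temperature it is cheaper to keep the charges in single file than to
hold a thickened curve against its own field. This leads to the following
result, proved in Appendix \ref{app.B}.

\begin{proposition}\label{p.cold}
There are $\beta_0$, $T$ and initial data satisfying Assumption
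\ref{a.main} such that the large deviation upper bound with rate function
$I_1$ fails for every $\beta\ge\beta_0$.
\end{proposition}

\appendix
\section{Measures of finite curvature}\label{app.A}

This appendix proves Proposition \ref{p.field}. We use two known theorems.
\begin{itemize}
\item (David--L\'eger \cite{Le}.) A Borel set $A\subset\C$ with
$\mathcal H^1(A)<\infty$ and $c^2(\mathcal H^1|_A)<\infty$ is rectifiable.
\item (Tolsa \cite[Chapters 3 and 8]{To}.) Suppose that
$\nu(B(z,r))\le Cr$ for all discs and $c^2(\nu|_Q)\le C\nu(Q)$ for all
squares. Then the Cauchy transform is bounded on $L^2(\nu)$, and the
principal value $C_\mu$ exists $\nu$-a.e.\ for every finite measure $\mu$.
\end{itemize}

\step1{Maximal density}
Let $M_\delta\mu$ be defined like $M\mu$, using only radii $r\ge\delta$.
Suppose that
\begin{equation}\label{e.pack}
\sum_k\mu(A_k)^3/r_k^2\le G
\end{equation}
whenever the $A_k$ are disjoint Borel sets contained in squares of side
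$r_k\ge\delta$. We claim that $\mu((M_\delta\mu)^2)\le CG$.

Using finitely many shifted grids, we may replace discs by dyadic squares of
side $r_Q\ge\delta$. The set $O_j:=\{M_\delta\mu>2^j\}$ is the union of the
maximal squares $Q$ with $\mu(Q)>2^jr_Q$. Each of them satisfies either
$\mu(Q)\le2\mu(Q\cap O_{j+1})$, or
$4^j\mu(Q)\le8\mu(Q\setminus O_{j+1})^3/r_Q^2$. The sets
$Q\setminus O_{j+1}$ are disjoint as $j$ and $Q$ vary. So the finite sum
$\Sigma:=\sum_{j\in\mathbb Z}4^j\mu(O_j)$ satisfies
$\Sigma\le\Sigma/2+8G$, which proves the claim.

Let $\mu$ have bounded density, and let $A$ lie in a square of side $r$ and
center $z_0$. Symmetrization gives
$\int_A(z-z_0)C_{\mu|_A}\d\mu=\mu(A)^2/2$. By the Cauchy--Schwarz inequality
and \eqref{e.mel}, $\mu(A)^3\le r^2c^2(\mu|_A)/3$. So \eqref{e.pack} holds
for all $\delta$ with $G=c^2(\mu)/3$, and
\begin{equation}\label{e.Rb}
\cR(\mu)\le C\,c^2(\mu)\qquad\text{for bounded densities.}
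\end{equation}

For $k$ points of a configuration lying in such a square, the same argument
bounds $k(k-1)^2/(2r^2N^3)$ by the part of the first formula in
\eqref{e.mel} that involves only these points. Since $k^3\le4k(k-1)^2+k$,
the measure $\mu_\bz$ satisfies \eqref{e.pack} with
$G=8D_N+(N\delta)^{-2}$. Also $c^2(\mu_\bz)\le6D_N$. We let $N\to\infty$
using lower semicontinuity, and then $\delta\downarrow0$. This proves the
last assertion of the proposition.

\step2{Mollified curvature}
Set $k_\eps(z):=\eps/(\eps+|z|)^2$, and let $Y_1,Y_2,Y_3\sim\rho$ be
independent. We claim that
$$
\E\,c^2(z_1+\eps Y_1,z_2+\eps Y_2,z_3+\eps Y_3)\le
C\,c^2(z_1,z_2,z_3)+C\sum_i\prod_{j\ne i}k_\eps(z_i-z_j).
$$
Let $r\le R$ be the shortest and longest sides of the triangle. If
$r\ge8\eps$, the angle opposite the longest side changes by $O(\eps/r)$, so
the new curvature is at most $Cc+C\eps/(rR)$. If $r<8\eps\le R$, the new
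curvature is at most $C/R$. If $R<8\eps$, we bound the new $c^2$ by four
over the product of two sides, and this has expectation at most $C/\eps^2$.
The claim follows in each case.

Let $\mu\in\cD$. Since $k_\eps*\mu\le CM\mu$, we get
$c^2(\mu^\eps)\le C\cR(\mu)$. More generally, for a Borel set $A$ and
$\nu:=(\mu|_A)^\eps$,
$$
c^2(\nu,\mu^\eps,\mu^\eps)\le C\Big[c^2(\mu|_A,\mu,\mu)+\int_A(M\mu)^2\d\mu
+\int(k_\eps*\mu|_A)\,M\mu\,\d\mu\Big].
$$
The right side tends to zero with $\mu(A)$, uniformly in $\eps$. For the
last term, note that $k_\eps*\mu|_A$ is dominated by $CM\mu\in L^2(\mu)$,
and that its $\mu$-integral is at most $C\int_AM\mu\,\d\mu$. By Melnikov's
identity,
\begin{gather*}
\nu(|C_\nu|^2)=\tfrac16c^2(\nu),\qquad
\mu^\eps(|C_\nu|^2)+2\Re\,\nu(C_\nu\overline{C_{\mu^\eps}})
=\tfrac12c^2(\nu,\nu,\mu^\eps),\\
\nu(|C_{\mu^\eps}|^2)+2\Re\,\mu^\eps(C_\nu\overline{C_{\mu^\eps}})
=\tfrac12c^2(\nu,\mu^\eps,\mu^\eps).
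\end{gather*}
We use these three identities in turn, with the Cauchy--Schwarz inequality,
$\nu\le\mu^\eps$ and $\mu^\eps(|C_{\mu^\eps}|^2)\le C\cR(\mu)$. They show
that
\begin{equation}\label{e.ui}
\sup_\eps\ \E\big[|C_{\mu^\eps}(X+\eps Y)|^2\,;\,X\in A\big]\to0
\qquad\text{as }\mu(A)\to0 .
\end{equation}

\step3{Blow-up}
The sets $A_k:=\{z:M\mu(z)\le k,\ c^2(\delta_z,\mu,\mu)\le k\}$ exhaust
$\mu$. Tolsa's theorem applies to $\mu|_{A_k}$, so $C_\mu$ exists
$\mu$-a.e. On the part of $A_k$ where the upper linear density of $\mu$
exceeds $1/k$, the measure $\mu$ is comparable to $\mathcal H^1$
\cite[Theorem 6.9]{Ma}. That part is rectifiable by the theorem of David and
L\'eger. Rectifiable sets have approximate tangents a.e., so the Lebesgue
differentiation theorem gives, for $\mu$-a.e.\ $z$, the vague convergence
$$
\mu_{z,\eps}:=\eps^{-1}\mu(z+\eps\,\cdot)\longrightarrow
\theta_\mu(z)\,\mathcal H^1|_{\tau(z)\R}.
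$$
Here $\tau(z)$ is a unit tangent vector. Where the upper density vanishes
the convergence is trivial, and we take $\tau=1$.

For $|y|\le1$,
$$
C_{\mu^\eps}(z+\eps y)-\int_{|z-\zeta|>\eps}\frac{\mu(\d\zeta)}{z-\zeta}
=\int\Big[C_\rho(y-\xi)+\frac{\mathbf 1_{\{|\xi|>1\}}}\xi\Big]\mu_{z,\eps}(\d\xi).
$$
The integrand is bounded by $C(1+|\xi|)^{-2}$, is equicontinuous in $y$, and
is continuous in $\xi$ off the unit circle. Also
$\mu_{z,\eps}(B(0,R))\le R\,M\mu(z)$. So we may pass to the limit, uniformly
in $y$. Since
$\mathrm{p.v.}\int_\R(\zeta-s)^{-1}\d s=-i\pi\operatorname{sgn}\Im\zeta$,
the limit is
$$
-i\pi\theta_\mu(z)\bar\tau(z)\,U(z,y),\qquad
U(z,y):=\int\operatorname{sgn}\Im\big(\bar\tau(z)(y-y')\big)\rho(y')\,\d y'.
$$
For fixed $z$, the variable $\Im(\bar\tau(z)Y)$ has a continuous
distribution function. Hence $U(z,Y)$ is uniform on $[-1,1]$.

\step4{Conclusion}
Step 3, Egorov's theorem and \eqref{e.ui} give (i), with $U=U(X,Y)$. The
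first bound in (ii) was proved in Step 2. The second follows by applying
\eqref{e.Rb} to $\mu^\eps$ and using the lower semicontinuity of $\cR$. If
$\nu\le a\mu$, then $\nu\in\cD$ and $c^2(\nu^\eps)\le a^3c^2(\mu^\eps)$,
which gives the third. \qed

\section{Proposition \ref{p.cold}}\label{app.B}

\step1{A discrete path}
Let $x_1<\dots<x_N$ be the zeros of the Hermite polynomial $H_N$, divided by
$\sqrt N$. It is classical that they are bounded, that
$\frac1N\sum_{l\ne n}(x_n-x_l)^{-1}=x_n$, that $x_{n+1}-x_n\ge1/N$, and that
their empirical measure tends to $\mu_{sc}$. Let the $y_n$ be independent
and uniform on $[-1,1]$. Set
$$
z_n(t):=x_n+is\,y_n,\qquad s:=(1-t)^+ .
$$
We claim that $\E D_N(\bz(t))\le C$ for $t<1$. The pair sum in
\eqref{e.mel} is bounded because of the spacing. Consider three indices
whose gaps from the middle one are $j\le k$. The curvature is four times the
area over the product of the sides, and it is at most two over any side.
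This gives the first of the bounds
$$
c^2\le C\,\frac{N^2}{k^2}\min\Big(1,\frac{s^2N^2}{j^2}\Big),\qquad
\E\,c^2\le\frac{CN}{s\sqrt{jk}} .
$$
For the second, apply
$|z_n-z_l|\ge(s|x_n-x_l||y_n-y_l|)^{1/2}$ to the two sides at the middle
point. Use the first bound for $k>sN$ and the second for $k\le sN$. The sum
over $j\le k$ is then at most $CN^2$, and the claim follows.

We fix realizations for which $\int_0^1D_N\,\d t$ and
$N^{-2}\sum_{n\ne l}|z_n(0)-z_l(0)|^{-1/2}$ are bounded, and
$\mu_{\bz(0)}$ converges to the product $\mu_*\in\cP_b$ of $\mu_{sc}$ and
the uniform law. Assumption \ref{a.main} holds by uniform integrability of
the logarithm. The empirical paths converge to a path $\bar\mu$ that rests
at $\mu_{sc}$ on $[1,T]$. By Example \ref{ex.semi},
$I_1(\bar\mu)\ge(T-1)/8$.

\step2{A tube}
Let $\beta\ge16$ and $\delta:=\beta^{-1/2}$. Consider the event that
$|Z^n_t-z_n(t)|\le\delta/N$ for all $n$ and all $t\le T$. On this event the
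spacing shows that each $F^n$ differs from its value at $\bz(t)$ by at most
$C\delta$. Therefore $\int_0^T\Gamma_N\,\d t\le C(1+T\delta^2)$, and also
$\Lambda_N(Z_T)\le C$. By the Cameron--Martin formula and the small ball
estimate for Brownian motion, the event has $\bW$-probability at least
$$
\exp\big(-Ca_N-CN^3\sigma_NT/\delta^2\big)=\exp\big(-Ca_N(1+T/\beta)\big).
$$
By \eqref{e.gir}, for large $N$ every neighborhood of $\bar\mu$ has
$\bP$-probability at least $\exp(-C_1a_N(1+T/\beta))$. The constant $C_1$
does not depend on $\beta$, $T$ or the neighborhood. Since $I_1$ is lower
semicontinuous, the upper bound with rate function $I_1$ would force
$(T-1)/8\le C_1(1+T/\beta)$. This is false for $\beta\ge\max(16,16C_1)$ and
$T>16C_1+2$. \qed

\end{document}
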